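\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\pd}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\id}{id}
\renewcommand{\labelenumi}{(\roman{enumi})}

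\title{Distributional scalar curvature bounds\\ in the Geroch--Traschen class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The scalar curvature of a continuous Riemannian metric with square integrable first derivatives is a well-defined distribution. We show that in every dimension $n\ge3$ this class contains scalar flat metrics of negative mass, and that its members with scalar curvature at least $1$ are uniformly dense on every closed manifold. Treating the smoothing operator as a variable, we prove on the other hand that lower bounds survive regularization if the metric is Dini continuous. The Dini condition is sharp.
\end{abstract}

\section{Introduction}

This article decides whether a lower bound for the scalar curvature of a continuous metric of class $W^{1,2}$, understood in the sense of distributions, has the consequences known for smooth metrics. In general it does not, and we determine the modulus of continuity at which the answer changes.

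The relevance of the exponent $2$ was recognized by Geroch and Traschen \cite{GT}. Curvature is a divergence plus a quadratic expression in the first derivatives of the metric. Hence $W^{1,2}$ is the natural Sobolev class in which to define it as a distribution, and for continuous metrics of this class it is the distributional limit of the curvatures of the mollified metrics. For the same reason this class is where linear distributional geometry and Colombeau's nonlinear theory are compared \cite{SV}. A different notion of lower bound asks that the metric be a uniform limit of smooth metrics which almost satisfy the bound. It rests on a theorem of Gromov \cite{Gromov}, reproved by Bamler \cite{Bamler}, and was developed by Burkhardt-Guim \cite{BG}. Obstructions to positive scalar curvature pass to such limits, so one would like to know that the first kind of bound implies the second.

Lee and LeFloch \cite{LL} proved the positive mass theorem with distributional curvature for spin manifolds and metrics in $C^0\cap W^{1,n}$. Jiang, Sheng and Zhang \cite{JSZ} showed that the Ricci flow preserves distributional lower bounds for metrics in $W^{1,p}$ with $p>n$. The strongest result known to us is due to Litzinger and Simon \cite{LS}. It gives this preservation on closed manifolds for every $p>2$, provided the metric is uniformly close to a smooth one, as is the case for continuous metrics. Lee and Tam \cite{LT} treated continuous metrics which are smooth outside a set of codimension greater than two. For discontinuous metrics there are counterexamples in high dimensions \cite{CFZ}. This leaves the class $C^0\cap W^{1,2}$ itself, where for Ricci curvature the distributional and synthetic lower bounds are known to agree \cite{MR}.

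We obtain the following results in every dimension $n\ge3$:
\begin{enumerate}
\item the positive mass theorem fails in $C^0\cap W^{1,2}_\loc$, even for scalar flat metrics on $\bR^n$ which are uniformly close to the Euclidean one (Theorem \ref{thm_mass});
\item every continuous metric on a closed manifold, for instance on a torus, is a uniform limit of metrics in $C^0\cap W^{1,2}$ with distributional scalar curvature at least $1$ (Theorem \ref{thm_flex});
\item for Dini continuous metrics in $W^{1,2}$, distributional lower bounds survive regularization, and torus rigidity and the positive mass inequality hold (Section \ref{sec_dini});
\item the examples in (i) and (ii) exist for every non-Dini modulus of continuity $\omega$ with $\omega(r)\le C\omega(r^2)$. Thus for $\omega(r)\approx|\log r|^{-\beta}$, lower bounds always survive regularization if and only if $\beta>1$ (Corollary \ref{cor_sharp}).
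\end{enumerate}

Our notion of smoothing operator is taken from Nigsch's description of Colombeau algebras \cite{Nigsch}. There, a nonlinear expression in distributions is regarded as a function of the \emph{smoothing operator}. Arbitrary point-dependent kernels are admitted, and the useful ones are singled out by operator estimates. In this language we describe the difference between the curvature of a smoothed metric and the smoothed curvature. For convolution kernels this difference is small in $L^1$ but has no sign (Section \ref{sec_defect}). For kernels adapted to the metric it has a sign (Section \ref{sec_adapted}). The problem thereby turns into the question whether the adapted operators are uniformly bounded on $L^1$. No theorem from Colombeau theory will be needed.

Several other ingredients have precedents. Controlling the negative part of the scalar curvature along Simon's flow \cite{Simon} by estimates which are integrable in time goes back to \cite{MS,ST}. That a harmonic conformal factor vanishing on a set produces negative mass underlies the zero area singularities of \cite{BJ}. The new point is that, for a suitable Cantor set, a change of coordinates makes such a singularity continuous, of class $W^{1,2}$, and invisible to the distributional curvature. This change of coordinates is modelled on quasiconformal maps between Cantor sets \cite{GV}. Section \ref{sec_flex} also uses Lohkamp's truncation \cite{Lohkamp} and the scaling of Cioranescu and Murat \cite{CM}.

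We deal only with Riemannian metrics, and we do not discuss the case of equality in the positive mass inequality.

\section{Notation}

Throughout, $M$ is a connected smooth manifold of dimension $n\ge3$ and $e$ is the Euclidean metric on $\bR^n$. By $\cM(M)$ we denote the set of continuous Riemannian metrics on $M$ whose components belong to $W^{1,2}_\loc$. Convergence in $\cM(M)$ means convergence both locally uniformly and in $W^{1,2}_\loc$. We write $R(g)$ for the scalar curvature. With $c_n=4(n-1)/(n-2)$, smooth metrics and smooth positive functions satisfy
\begin{equation}\label{conformal}
R(u^{4/(n-2)}g)=u^{-(n+2)/(n-2)}\bigl(-c_n\Delta_gu+R(g)u\bigr).
\end{equation}

A metric is \emph{asymptotically flat} if the complement of a compact set is diffeomorphic to the exterior of a ball in $\bR^n$, and if there $g$ is smooth, $R(g)$ is integrable and $\pd^\alpha(g-e)=O(|x|^{-q-|\alpha|})$ for $|\alpha|\le2$ and some $q>(n-2)/2$. The ADM mass $m(g)$ is normalized such that $(1+\frac m2|x|^{2-n})^{4/(n-2)}e$ has mass $m$.

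A \emph{modulus} is a continuous, concave, nondecreasing function $\omega\colon[0,1]\to[0,\infty)$ which vanishes exactly at $0$. Then $\omega(r)/r$ is nonincreasing; in particular, $\omega(r)\ge\omega(1)r$. A tensor field is of class $C^\omega$ if locally its components have a multiple of $\omega$ as modulus of continuity. We call $\omega$ \emph{Dini} if $\int_0^1\omega(r)\,\ud r/r<\infty$, and \emph{slow} if $\omega(r)/\omega(r^2)$ is bounded on $(0,1]$. A slow modulus is bounded below near $0$ by a negative power of $|\log r|$, so H\"older continuous functions are then of class $C^\omega$.

The letters $c$ and $C$ stand for positive constants depending only on $n$, and $a\asymp b$ means $cb\le a\le Cb$. Other dependencies are indicated by subscripts or primes. Finally, $f_+=\max(f,0)$.

\section{Curvature and smoothing operators}\label{sec_defect}

In a chart, the scalar curvature of a smooth metric has the form
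\begin{equation}\label{curv}
R(g)=\pd_i\bigl(A^{ijkl}(g)\,\pd_jg_{kl}\bigr)+B(g)(\pd g,\pd g),
\end{equation}
where $A^{ijkl}(g)=g^{ik}g^{jl}-g^{ij}g^{kl}$ and $B(g)$ is a bilinear form depending smoothly on $g$. The right hand side makes sense as a distribution for $g\in\cM(M)$, and it depends continuously on $g$. Since smooth metrics are dense, these local distributions agree on overlaps of charts and define $R(g)\in\cD'(M)$.

\begin{definition}
Let $g\in\cM(M)$ and let $\sigma$ be a continuous function on $M$. We write $R(g)\ge\sigma$ if the distribution $R(g)-\sigma$ is nonnegative. For closed $M$, we say that this bound \emph{survives regularization} if there are smooth metrics $g_j$ converging uniformly to $g$ and numbers $\eta_j\to0$ with $R(g_j)\ge\sigma-\eta_j$.
\end{definition}

In \cite{LL} the test functions are multiplied by the volume density of $g$. This gives the same lower bounds, because \eqref{curv} extends by continuity to compactly supported test functions in $C^0\cap W^{1,2}$.

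Until the end of Section \ref{sec_adapted}, $M$ is closed. Norms, integrals and the connection $\nabla$ refer to a smooth background metric $h$.

As in \cite{Nigsch}, a \emph{smoothing operator} is a continuous linear map $\Phi$ from distributions to smooth functions. It is given by a kernel $\vec\varphi$ via $(\Phi u)(x)=\langle u,\vec\varphi(x)\rangle$. If $\Phi$ also acts on tensors and $\Phi g$ is a metric, we may form the \emph{defect}
\[
R(\Phi g)-\Phi R(g),
\]
which we view as a function of $\Phi$.

We first evaluate it on convolutions. Choose a finite atlas, a subordinate partition of unity $(\chi_a)_a$ and a nonnegative mollifier $\rho_\delta=\delta^{-n}\rho(\cdot/\delta)$ with compact support. For small $\delta>0$ set $\Phi_\delta u=\sum_a\chi_au^a_\delta$, where $u^a_\delta$ is obtained by convolving the components of $u$ in the $a$-th chart with $\rho_\delta$. The next statement is a form of the Friedrichs lemma.

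\begin{proposition}\label{prop_defect}
For $g\in\cM(M)$ we have $R(\Phi_\delta g)-\Phi_\delta R(g)\to0$ in $L^1$ as $\delta\to0$. In particular, $R(g)\ge\sigma$ implies $\|(\sigma-R(\Phi_\delta g))_+\|_{L^1}\to0$.
\end{proposition}
\begin{proof}
Write $g_\delta=\Phi_\delta g$. Near $\supp\chi_a$, both $g_\delta$ and $g^a_\delta$ converge to $g$ uniformly and in $W^{1,2}$, and
\begin{equation}\label{moll}
\|g_\delta-g\|_{L^2}+\|g^a_\delta-g\|_{L^2}=O(\delta),\qquad \delta\|\pd^2g^a_\delta\|_{L^2}\to0.
\end{equation}
The last assertion holds because $\delta\,\pd^2g^a_\delta=\pd g*(\pd\rho)_\delta$ and $\pd\rho$ has integral zero.

For a smooth metric $\gamma$ we have $R(\gamma)=A(\gamma)\nabla^2\gamma+N(\gamma)$, where $N$ extends to a continuous map $\cM(M)\to L^1$. Since $\sum_a\chi_a=1$, the terms of $\nabla^2g_\delta$ in which a derivative falls on some $\chi_a$ add up to a tensor which tends to $0$ in $L^2$. Up to terms tending to $0$ in $L^1$ we therefore have
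\[
R(g_\delta)-\sum_a\chi_aR(g^a_\delta)=\sum_a\chi_a\bigl(A(g_\delta)-A(g^a_\delta)\bigr)\nabla^2g^a_\delta,
\]
and this tends to $0$ in $L^1$ by \eqref{moll}.

In the $a$-th chart, \eqref{curv} gives
\begin{align*}
R(g^a_\delta)-R(g)*\rho_\delta={}&\pd\bigl((A(g^a_\delta)-A(g))\,\pd g^a_\delta\bigr)\\
&+\pd\bigl(A(g)(\pd g*\rho_\delta)-(A(g)\pd g)*\rho_\delta\bigr)\\
&+B(g^a_\delta)(\pd g^a_\delta,\pd g^a_\delta)-\bigl(B(g)(\pd g,\pd g)\bigr)*\rho_\delta.
\end{align*}
The first line on the right tends to $0$ in $L^1_\loc$ by the product rule and \eqref{moll}. Both terms of the last line tend to $B(g)(\pd g,\pd g)$. For the second line we use the commutator lemma \cite[Lemma II.1]{DL}: if $b\in W^{1,2}_\loc$ and $u\in L^2_\loc$, then $\pd_i(b\,(u*\rho_\delta)-(bu)*\rho_\delta)\to0$ in $L^1_\loc$.

The second claim follows since $\Phi_\delta R(g)\ge\Phi_\delta\sigma$ and $\Phi_\delta\sigma\to\sigma$ uniformly.
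\end{proof}

\section{Adapted smoothing kernels}\label{sec_adapted}

To give the defect a sign we let the kernel depend on the metric. The Ricci--DeTurck flow with background $h$ is
\[
\pd_tg=-2\Ric(g)+\mathrm L_Wg,\qquad W^k=g^{ij}\bigl(\Gamma(g)^k_{ij}-\Gamma(h)^k_{ij}\bigr).
\]
Along a solution $g_t$ we set $L=\pd_t-g_t^{ab}\nabla_a\nabla_b$. By \cite[Lemma 2.1]{Shi} the equation reads
\begin{equation}\label{flow}
Lg=\cQ(g)(\nabla g,\nabla g)+Z(g).
\end{equation}
Here $\cQ(g)$ is bilinear with coefficients quadratic in $g^{-1}$, and $Z(g)$ is a contraction of $g$, $g^{-1}$ and the curvature of $h$. Smooth initial data have a unique smooth solution for a short time.

We use the following a priori estimates (\cite[Section 4]{Simon}, see also \cite[Section 2]{LT}). There is $\e_0>0$, depending only on $n$, such that a smooth solution with $|g_t-h|\le2\e_0$ on a time interval $[0,T]\subseteq[0,1]$ satisfies
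\begin{equation}\label{simon}
|\nabla^mg_t|\le C_{h,m}\,t^{-m/2}\qquad(m\ge1).
\end{equation}
Moreover, bounds for all derivatives of $g_0$ on an open set imply bounds for all derivatives of $g_t$ on its compact subsets, uniformly for $t\in[0,T]$. We are free to decrease $\e_0$.

\begin{lemma}\label{lem_flow}
If $\e_0$ is small enough, there is $T>0$ depending only on $(M,h)$ with the following property. For each smooth $g_0$ with $|g_0-h|\le\e_0$ the solution exists on $[0,T]$ and satisfies $|g_t-h|\le2\e_0$. For each smooth metric $\gamma$ with $|\gamma-h|\le\e_0$ and $0\le s\le t\le T$,
\begin{equation}\label{close}
|g_s-\gamma|\le C_h\bigl(\|g_0-\gamma\|_\infty+\sqrt t\,\|\nabla\gamma\|_\infty+t\|\nabla^2\gamma\|_\infty+t\bigr).
\end{equation}
\end{lemma}
\begin{proof}
Put $d=g-\gamma$. As long as $|g-h|\le2\e_0$ we have $|d|\le3\e_0$, and \eqref{flow} gives
\begin{align*}
L|d|^2&=-2g^{ab}\langle\nabla_ad,\nabla_bd\rangle+2\bigl\langle d,\ g^{ab}\nabla_a\nabla_b\gamma+\cQ(g)(\nabla g,\nabla g)+Z(g)\bigr\rangle\\
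&\le-|\nabla d|^2+C\e_0\bigl(|\nabla d|^2+|\nabla\gamma|^2\bigr)+C_h|d|\bigl(|\nabla^2\gamma|+1\bigr)\\
&\le|\nabla\gamma|^2+C_h|d|\bigl(|\nabla^2\gamma|+1\bigr).
\end{align*}
For $\gamma=h$ the maximum principle yields $|g_t-h|^2\le\e_0^2+C_ht$. Hence the bound $2\e_0$ is not reached up to a time $T$ depending only on $(M,h)$, and by \eqref{simon} the solution extends to this time. For general $\gamma$, the maximum $\mu$ of $|d|$ on $[0,t]\times M$ satisfies
\[
\mu^2\le\|g_0-\gamma\|_\infty^2+t\|\nabla\gamma\|_\infty^2+C_ht\mu\bigl(\|\nabla^2\gamma\|_\infty+1\bigr),
\]
which implies \eqref{close}.
\end{proof}

\begin{definition}
Given such a solution, the \emph{adapted smoothing operator} $P_t$, $0<t\le T$, maps a function $v_0$ to the value at time $t$ of the solution of $Lv=0$ with initial datum $v_0$.
\end{definition}

The kernel of $P_t$ is the fundamental solution of $L$. It is smooth and nonnegative, and $P_t1=1$. The maximum principle also gives
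\begin{equation}\label{approx}
|P_tv-v|\le Ct\|\nabla^2v\|_\infty\qquad(v\in C^\infty(M)).
\end{equation}
The scalar curvature evolves by $\pd_tR=\Delta_gR+W(R)+2|\Ric|_g^2$, and $\Delta_g+W=g^{ab}\nabla_a\nabla_b$ on functions. Thus $LR\ge0$, and
\begin{equation}\label{sign}
R(g_t)-P_tR(g_0)\ge0.
\end{equation}
This is the sign we were looking for. In order to combine it with Proposition \ref{prop_defect} we need a bound for $P_t$ on $L^1$ which is uniform for the initial data $\Phi_\delta g$.

\begin{proposition}\label{prop_kernel}
Let $\omega$ be a modulus and $g$ a metric of class $C^\omega$. Choose $h$ with $|g-h|<\e_0$. Let $g^\delta_t$ be the solution starting at $\Phi_\delta g$ and $P^\delta_t$ its adapted smoothing operator. There are $\delta_0,T,C'>0$ such that for $0<\delta\le\delta_0$ and $0<t\le T$,
\begin{gather}
|g^\delta_t-\Phi_\delta g|+\sqrt t\,|\nabla g^\delta_t|+t|\nabla^2g^\delta_t|\le C'\omega(\sqrt t),\label{omega}\\
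\|P^\delta_t\|_{L^1\to L^1}\le\exp\Bigl(C'\int_0^{\sqrt t}\frac{\omega(r)}r\,\ud r\Bigr).\label{lone}
\end{gather}
\end{proposition}
\begin{proof}
Primed constants are independent of $\delta$ and $t$. Choose $\delta_0\le1$ such that $|\Phi_rg-h|\le\e_0$ for $r\le\delta_0$. For these $r$,
\[
|\Phi_rg-g|\le C'\omega(r),\qquad|\nabla^m\Phi_rg|\le C'_m\,\omega(r)r^{-m}\quad(m\ge1).
\]
Decrease the time $T$ of Lemma \ref{lem_flow} so that $\sqrt T$ is smaller than $\delta_0$ and than the injectivity radius of $h$. Fix $t\le T$ and put $\gamma=\Phi_rg$ with $r=\max(\delta,\sqrt t)$. Since $\omega$ is nondecreasing and $\omega(r)r^{-m}$ is nonincreasing, in both cases
\begin{equation}\label{gamma}
|\Phi_\delta g-\gamma|+t^{m/2}|\nabla^m\gamma|\le C'_m\,\omega(\sqrt t)\qquad(m\ge1).
\end{equation}
Write $g_s=g^\delta_s$ and $d_s=g_s-\gamma$. By \eqref{close} we have $|d_s|\le C'\omega(\sqrt t)$ for $s\le t$.

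We now regard \eqref{flow} as a linear system for $d$:
\[
Ld-\cQ(g_s)(\nabla g_s,\nabla d)=g_s^{ab}\nabla_a\nabla_b\gamma+\cQ(g_s)(\nabla g_s,\nabla\gamma)+Z(g_s).
\]
Consider it for $t/2\le s\le t$ in normal coordinates for $h$ on a ball of radius $\sqrt t$, and rescale parabolically to unit size. The resulting system is uniformly parabolic with scalar principal part. By \eqref{simon} and \eqref{flow}, all derivatives of its coefficients are bounded independently of $\delta$ and $t$. By \eqref{gamma}, its right hand side and the first derivatives thereof are bounded by $C'\omega(\sqrt t)$. The interior Schauder estimate \cite{LSU} bounds the first two spatial derivatives of the solution, at the centre and at the final time, by a multiple of the sum of its supremum and the $C^1$ norm of the right hand side. Scaling back,
\[
\sqrt t\,|\nabla d_t|+t|\nabla^2d_t|\le C'\omega(\sqrt t).
\]
Together with \eqref{gamma} this proves \eqref{omega}.

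Let $v\ge0$ be smooth and $v_t=P^\delta_tv$. Two integrations by parts and \eqref{omega} give
\[
\frac{\ud}{\ud t}\int v_t=\int v_t\,\nabla_b\nabla_ag_t^{ab}\le C'\,\frac{\omega(\sqrt t)}t\int v_t.
\]
Gronwall's lemma and the positivity of the kernel yield \eqref{lone}.
\end{proof}

\section{Dini continuous metrics}\label{sec_dini}

\begin{theorem}\label{thm_dini}
Let $M$ be closed, $\omega$ a Dini modulus and $g\in\cM(M)$ of class $C^\omega$. Suppose $R(g)\ge\sigma$ with $\sigma$ continuous. Then there are smooth metrics $g_t$, $0<t\le T$, such that as $t\to0$:
\begin{enumerate}
\item $g_t\to g$ uniformly, and in $C^\infty_\loc$ on every open set where $g$ is smooth;
\item $R(g_t)\ge\sigma-o(1)$ uniformly on $M$.
\end{enumerate}
If $\sigma$ is constant, then $R(g_t)\ge\sigma$ for all $t$.
\end{theorem}
\begin{proof}
We use the notation of Proposition \ref{prop_kernel}. By \eqref{simon} and \eqref{flow} there is a sequence $\delta\to0$ along which $g^\delta_t$ converges in $C^\infty_\loc((0,T]\times M)$ to a family of metrics $g_t$. By \eqref{omega}, $|g_t-g|\le C'\omega(\sqrt t)$. Where $g$ is smooth, the derivatives of $\Phi_\delta g$ are locally bounded uniformly in $\delta$, so those of $g_t$ are locally bounded uniformly in $t$. This gives (i).

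Let $\eta>0$ and choose a smooth $\sigma'$ with $\sigma-\eta\le\sigma'\le\sigma$. With $f_\delta=(\sigma-R(\Phi_\delta g))_+$ we have $R(\Phi_\delta g)\ge\sigma'-f_\delta$. Hence \eqref{sign} and \eqref{approx} give
\[
R(g^\delta_t)\ge P^\delta_t\sigma'-P^\delta_tf_\delta\ge\sigma'-Ct\|\nabla^2\sigma'\|_\infty-P^\delta_tf_\delta.
\]
By Proposition \ref{prop_defect}, \eqref{lone} and the Dini condition, the last term tends to $0$ in $L^1$ as $\delta\to0$. Therefore $R(g_t)\ge\sigma'-Ct\|\nabla^2\sigma'\|_\infty$, which proves (ii). For constant $\sigma$ take $\sigma'=\sigma$.
\end{proof}

\begin{corollary}\label{cor_rigid}
Let $\omega$ be a Dini modulus, and let $g\in\cM(M)$ be of class $C^\omega$ with $R(g)\ge0$.
\begin{enumerate}
\item If $M=\bT^n$, then $(M,g)$ is isometric, as a metric space, to a flat torus.
\item If $g$ is asymptotically flat, and $n\le7$ or $M$ is spin, then $m(g)\ge0$.
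\end{enumerate}
\end{corollary}
\begin{proof}
(i) The metrics $g_t$ have $R(g_t)\ge0$, so they are flat \cite{GL}. Their diameters are bounded above and their volumes are bounded below. By Mahler's compactness theorem for lattices, a subsequence of these flat tori converges to a flat torus. On the other hand, their distance functions converge uniformly to that of $g$.

(ii) Let $g$ be smooth outside the compact set $K$, and let $\Omega$ be a relatively compact open neighbourhood of $K$. By doubling a larger domain we embed $(\Omega,g)$ in a closed manifold whose metric is smooth outside $K$. The scalar curvature of that metric has a continuous lower bound $\sigma$ vanishing on $\Omega$. Apply Theorem \ref{thm_dini}, choose $\chi\in C_c^\infty(\Omega)$ with values in $[0,1]$ and equal to $1$ near $K$, and put $\tilde g_t=\chi g_t+(1-\chi)g$ on $M$. These metrics are smooth, agree with $g$ outside $\Omega$ and converge uniformly to $g$. The convergence is smooth away from $K$. Hence $R(\tilde g_t)\ge-f_t$, where the $f_t\ge0$ are smooth, have support in a fixed compact set and tend to $0$ uniformly.

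We finish with the usual conformal correction (\cite[Lemma 3.2]{SY}, \cite[Section 4]{Miao}). Since the Sobolev constants of $\tilde g_t$ are uniformly bounded, for small $t$ the equation $c_n\Delta_{\tilde g_t}u+f_tu=0$ has a positive solution $u_t$ tending to $1$ at infinity, and the mass of $u_t^{4/(n-2)}\tilde g_t$ tends to $m(g)$. By \eqref{conformal} this metric has nonnegative scalar curvature. Its mass is nonnegative by the smooth positive mass theorem \cite{SY,Schoen,Witten}.
\end{proof}

The assumption that $n\le7$ or that $M$ is spin enters only through the smooth theorem in the last step.

\section{A Cantor set and its potential}\label{sec_cantor}

We turn to the counterexamples. They start from a Cantor set whose relative capacity at the $k$-th scale is a small number $\kappa_k$. Divergence of $\sum\kappa_k$ will force a harmonic function to vanish on this set, while $\kappa_k\to0$ will keep the function almost constant at each single scale.

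From now on $\omega$ is a slow modulus which is not Dini. For $0<\kappa_0\le1/3$ put $\kappa_k=\kappa_0\,\omega((3/4)^k)/\omega(1)$. Then
\begin{equation}\label{kappa}
\kappa_{k+1}\le\kappa_k\le\tfrac43\kappa_{k+1},\qquad\kappa_k\to0,\qquad\sum_k\kappa_k=\infty.
\end{equation}
We will take $\kappa_0$ small; the constants $c,C$ do not depend on it. Define $a_k$ and $\ell_k$ by
\[
a_k=\prod_{j<k}(1-\kappa_j),\qquad\ell_k^{2-n}=2^{nk}\kappa_ka_k/\kappa_0.
\]
Then $a_k\to0$, $\ell_0=1$ and $2^{-n}\le(\ell_{k+1}/\ell_k)^{n-2}\le2^{1-n}$. Consequently,
\[
\tfrac18\le\ell_{k+1}/\ell_k\le r_n:=2^{-(n-1)/(n-2)}<\tfrac12.
\]

The only cube of generation $0$ is $Q_0=[-\frac12,\frac12]^n$. The \emph{children} of a cube of generation $k$ are the $2^n$ closed cubes of side $\ell_{k+1}$ in its corners; they make up generation $k+1$. Let $S$ be the set of points which lie in a cube of every generation. In what follows $Q$ is one of these cubes, $k$ its generation, $x_Q$ its centre and $Q^-$ its parent.

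Put $\tau=(1-2r_n)/4$. Let $Q'$ and $Q''$ be the closed cubes with centre $x_Q$ and sides $(1+2\tau)\ell_k$ and $(1+4\tau)\ell_k$. For the children $I$ of $Q$, the cubes $I''$ lie in the interior of $Q'$ and have mutual distance at least $2\tau\ell_k$. In particular, the cubes $Q''$ of one generation are disjoint. The sets
\[
A_Q=Q''\setminus\bigcup_{I^-=Q}I''
\]
partition $Q_0''\setminus S$, and $\dist(x,S)\asymp\ell_k$ for $x\in A_Q$.

We use potentials with kernel $|x-y|^{2-n}$ and the classical facts about them found in \cite{Landkof}. Let $\mu_Q$ be the probability measure on $S\cap Q$ which gives equal mass to the descendants of $Q$ of any one generation, and let $V_Q$ be its potential. Let $x\in S\cap Q$ and $j\ge k$. The points whose last common cube with $x$ has generation $j$ carry the mass $(1-2^{-n})2^{-n(j-k)}$, and their distance from $x$ is comparable to $\ell_j$. Since $\kappa_ja_j=a_j-a_{j+1}$, we obtain
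\begin{equation}\label{VQ}
V_Q(x)\asymp\sum_{j\ge k}2^{-n(j-k)}\ell_j^{2-n}=\frac{2^{nk}a_k}{\kappa_0}=\frac{\ell_k^{2-n}}{\kappa_k}\qquad(x\in S\cap Q).
\end{equation}
Thus $\capa(S\cap Q)\ge c\kappa_k\ell_k^{n-2}$, and \eqref{kappa} gives
\[
\int_0^1\capa(S\cap B_r(x))\,r^{1-n}\,\ud r=\infty\qquad(x\in S).
\]
By Wiener's criterion every point of $S$ is regular. Hence, if $\nu$ is the equilibrium measure of $S$, with $\nu(S)=\capa(S)>0$, the function
\begin{equation}\label{U}
U(x)=1-\int|x-y|^{2-n}\,\ud\nu(y)
\end{equation}
is continuous on $\bR^n$ and vanishes on $S$. On the connected set $\bR^n\setminus S$ it is harmonic and positive. To describe its size near $Q$ we set
\[
H_Q(x)=U(x)+\int_Q|x-y|^{2-n}\,\ud\nu(y),\qquad U_Q=H_Q(x_Q).
\]
The function $H_Q$ is harmonic in the interior of $Q''$, and $0<H_Q\le1$. Note that $U_{Q_0}=1$.

\begin{lemma}\label{lem_potential}
If $\kappa_0$ is small enough, depending only on $n$, then:
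\begin{enumerate}
\item $|U_I-U_Q|\le C\kappa_kU_Q$ for each child $I$ of $Q$;
\item $|U-U_Q|+\ell_k|\pd U|\le C\kappa_kU_Q$ on $A_Q$, and $|U-1|+|\pd U|\le C\kappa_0$ outside $Q_0''$;
\item $\sum_Q\kappa_k^2U_Q^2\ell_k^{n-2}<\infty$, the sum extending over the cubes of all generations.
\end{enumerate}
\end{lemma}
\begin{proof}
By Harnack's inequality $H_Q\asymp U_Q$ on $Q$. Since $U$ vanishes on $S$, Fubini's theorem gives $\int H_Q\,\ud\mu_Q=\int_QV_Q\,\ud\nu$. With \eqref{VQ} we conclude that
\begin{equation}\label{nu}
\nu(Q)\asymp\kappa_kU_Q\ell_k^{n-2}.
\end{equation}

Let $Q_0\supset\dots\supset Q_k=Q$ be the chain of ancestors of $Q$ and put $b_Q=\kappa_kU_Q/\ell_k$. The set $S\cap Q_j\setminus Q_{j+1}$ has distance at least $c\ell_j$ from $Q''$, so
\begin{equation}\label{grad}
\sup_{Q''}|\pd H_Q|\le C\sum_{j<k}\nu(Q_j)\ell_j^{1-n}\le C\sum_{j<k}b_{Q_j}.
\end{equation}
We show by induction on $k$ that $\sum_{j\le k}b_{Q_j}\le9b_Q$. This is clear for $k=0$. Suppose it holds for $Q$, and let $I$ be a child of $Q$. Then
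\[
U_I-U_Q=H_Q(x_I)-H_Q(x_Q)-\int_{Q\setminus I}|x_I-y|^{2-n}\,\ud\nu(y),
\]
so \eqref{nu} and \eqref{grad} give the estimate in (i). For small $\kappa_0$ it implies $U_Q\le\frac43U_I$. Therefore $b_Q\le\frac43\cdot\frac43\cdot\frac12\,b_I=\frac89b_I$ and $9b_Q+b_I\le9b_I$. This completes the induction and proves (i).

We now know that $\ell_k|\pd H_Q|\le C\kappa_kU_Q$ on $Q''$. On $A_Q$, both $H_Q-U$ and $\ell_k|\pd(H_Q-U)|$ are at most $C\nu(Q)\ell_k^{2-n}\le C\kappa_kU_Q$. This gives the first part of (ii). The second part follows from $\nu(S)\le C\kappa_0$.

By \eqref{nu}, the sum in (iii) is comparable to
\[
\sum_Q\nu(Q)^2\ell_k^{2-n}=\iint\sum_{Q\ni x,y}\ell_k^{2-n}\,\ud\nu(x)\,\ud\nu(y).
\]
The inner sum has at most one term per generation, and $|x-y|\le\sqrt n\,\ell_k$ for each of them. It is therefore at most $C|x-y|^{2-n}$, and the integral is at most $C\nu(S)$.
\end{proof}

\section{Negative mass}\label{sec_mass}

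The metric $U^{4/(n-2)}e$ is scalar flat on $\bR^n\setminus S$ and has mass $-2\nu(S)$, but it degenerates on $S$. We remove the degeneracy by shrinking each cube $Q$ by the factor
\[
\lambda_Q=U_Q^{2/(n-2)}\le1.
\]

Fix a smooth function $\chi$ which equals $1$ on $Q_0'$ and has support in the interior of $Q_0''$. For $k\ge1$ define
\[
\theta_Q(x)=x+\Bigl(\frac{\lambda_Q}{\lambda_{Q^-}}-1\Bigr)\,\chi\Bigl(\frac{x-x_Q}{\ell_k}\Bigr)(x-x_Q).
\]
By Lemma \ref{lem_potential} (i) and \eqref{kappa},
\begin{equation}\label{theta}
|\lambda_Q/\lambda_{Q^-}-1|+|D\theta_Q-\id|+\ell_k|D^2\theta_Q|\le C\kappa_k.
\end{equation}
We take $\kappa_0$ so small that the right hand side is at most $1/2$. Then $\theta_Q$ is a diffeomorphism of $\bR^n$. It is the identity outside a compact subset of the interior of $Q''$, and hence maps $Q''$ onto itself.

\begin{lemma}\label{lem_map}
There is a homeomorphism $\Psi$ of $\bR^n$ with the following properties.
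\begin{enumerate}
\item $\Psi$ is the identity on $A_{Q_0}$ and outside $Q_0''$.
\item $\Sigma=\Psi(S)$ has measure zero, and $\Psi\colon\bR^n\setminus S\to\bR^n\setminus\Sigma$ is a diffeomorphism.
\item $D\Psi=\lambda_{Q^-}D\theta_Q$ on $A_Q$ if $k\ge1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Psi_0=\id$. Define $\Psi_k=\Psi_{k-1}\circ\theta_Q$ on $Q''$ for each $Q$ of generation $k$, and $\Psi_k=\Psi_{k-1}$ elsewhere. These maps are diffeomorphisms. Since $\theta_Q(Q'')=Q''\subset(Q^-)'$, induction shows that $D\Psi_k=\lambda_{Q^-}D\theta_Q$ on $Q''$, and in particular $D\Psi_k=\lambda_Q\id$ on $Q'$.

For all $j\ge k$ we have $\Psi_j(Q'')=\Psi_{k-1}(Q'')$, which is a cube of side at most $C\ell_k$. Outside the cubes $Q''$ of generation $k$ we have $\Psi_j=\Psi_{k-1}$. Hence $\Psi_j$ converges uniformly to a continuous map $\Psi$, and the sequence is eventually constant near each point outside $S$.

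Two distinct points do not lie in a common cube $Q''$ once $k$ is large. Since $\Psi(Q'')\subseteq\Psi_{k-1}(Q'')$, since $\Psi=\Psi_{k-1}$ outside these disjoint cubes, and since $\Psi_{k-1}$ is injective, their images under $\Psi$ are distinct. A continuous injection of $\bR^n$ which is the identity outside a compact set is a homeomorphism. Finally, the measure of $\Sigma$ is at most $C2^{nk}\ell_k^n\le C(2r_n)^{nk}$ for all $k$.
\end{proof}

We also need to know when a singular set is not seen by the distributional curvature. We say that a compact set $\Sigma\subset M$ has \emph{capacity zero} if there are smooth functions $\zeta_i\colon M\to[0,1]$, each vanishing near $\Sigma$, such that $\zeta_i\to1$ almost everywhere and $\ud\zeta_i\to0$ in $L^2_\loc$. This property passes to finite unions.

\begin{lemma}\label{lem_remove}
Let $g\in\cM(M)$ be smooth outside a compact set $\Sigma$ of capacity zero, and let $\Lambda\in\bR$. If $R(g)\ge\Lambda$, or $R(g)=\Lambda$, holds on $M\setminus\Sigma$, then the same relation holds in $\cD'(M)$.
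\end{lemma}
\begin{proof}
Let $\varphi$ be a test function in a chart. Then $\varphi\zeta_i\to\varphi$ in $W^{1,2}$ and boundedly almost everywhere. In \eqref{curv} we have $A(g)\pd g\in L^2_\loc$ and $B(g)(\pd g,\pd g)\in L^1_\loc$. Hence $\langle R(g)-\Lambda,\varphi\zeta_i\rangle\to\langle R(g)-\Lambda,\varphi\rangle$.
\end{proof}

\begin{theorem}\label{thm_mass}
Let $n\ge3$, $\eta>0$, and let $\omega$ be a slow modulus which is not Dini. There is an asymptotically flat metric $g\in\cM(\bR^n)$ of class $C^\omega$, smooth outside a compact set of capacity zero, such that
\[
|g-e|\le\eta,\qquad R(g)=0\text{ in }\cD'(\bR^n),\qquad m(g)<0.
\]
\end{theorem}
\begin{proof}
Define $g=\Psi_*(U^{4/(n-2)}e)$ on $\bR^n\setminus\Sigma$ and $g=e$ on $\Sigma$. Outside $\Sigma$ this metric is smooth, and it is scalar flat by \eqref{conformal}. Outside $Q_0''$ it equals $U^{4/(n-2)}e$. By \eqref{U} it is asymptotically flat with $m(g)=-2\nu(S)<0$.

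\emph{Continuity.} For $x\in A_Q$ and $k\ge1$, Lemma \ref{lem_map} shows that the matrix of $g$ at $\Psi(x)$ is
\[
\bigl(U(x)/U_{Q^-}\bigr)^{4/(n-2)}\bigl(D\theta_Q(x)\,D\theta_Q(x)^{\mathsf T}\bigr)^{-1}.
\]
Lemma \ref{lem_potential} (i), (ii) and \eqref{theta} therefore give
\begin{equation}\label{gest}
|g-e|\le C\kappa_k,\qquad|\pd g|\le\frac{C\kappa_k}{\lambda_Q\ell_k}\qquad\text{on }\Psi(A_Q).
\end{equation}
The same estimates, with $k=0$, hold on $A_{Q_0}$ and outside $Q_0''$. In particular $|g-e|\le C\kappa_0$, which is at most $\min(\eta,1/2)$ for small $\kappa_0$. If a point of $\Psi(A_Q)$ approaches $\Sigma$, the generation of $Q$ tends to infinity. Since $\kappa_k\to0$, $g$ is continuous.

\emph{The modulus of continuity.} Let $E_k$ be the union of the sets $\Psi(Q'')$ over generation $k$. On this closed set $|g-e|\le C\kappa_k$. Outside it $|\pd g|\le C\,16^k$, because $\lambda_Q\ell_j\ge16^{-j}$ for cubes of generation $j$. Suppose $32^{-k-1}<|y-y'|\le32^{-k}$ with $k\ge4$. Split the segment from $y$ to $y'$ at its first and last points in $E_k$, if there are any. This gives
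\[
|g(y)-g(y')|\le C2^{-k}+C\kappa_k\le C'\omega((3/4)^k).
\]
As $\omega$ is slow and $(3/4)^{16k}\le32^{-k-1}$, the right hand side is at most $C''\omega(|y-y'|)$.

\emph{Sobolev regularity.} The measure of $\Psi(A_Q)$ is at most $C(\lambda_Q\ell_k)^n$, and $\lambda_Q^{n-2}=U_Q^2$. By \eqref{gest} and Lemma \ref{lem_potential} (ii), (iii),
\begin{equation}\label{energy}
\int_{Q_0''\setminus\Sigma}|\pd g|^2+\int_{Q_0''\setminus S}|\pd U|^2\le C\sum_Q\kappa_k^2U_Q^2\ell_k^{n-2}<\infty.
\end{equation}
Choose a smooth $\vartheta\colon\bR\to[0,1]$ which is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$, and set $\zeta_i=\vartheta(i\,U\circ\Psi^{-1})$. Since $U$ is continuous and vanishes exactly on $S$, these functions are smooth, vanish near $\Sigma$ and tend to $1$ outside $\Sigma$. As $g$ is uniformly equivalent to $e$,
\[
\int|\pd\zeta_i|^2\le C\int|\ud\zeta_i|_g^2\,\ud\vol_g=C\int U^2|\pd(\vartheta(iU))|^2\le C\int_{\{0<U\le2/i\}}|\pd U|^2.
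\]
This tends to $0$ by \eqref{energy}, so $\Sigma$ has capacity zero. Moreover, $\zeta_ig\to g$ in $L^2_\loc$, and $\pd(\zeta_ig)=\zeta_i\pd g+g\,\pd\zeta_i$ converges in $L^2_\loc$. Hence $g\in\cM(\bR^n)$, and Lemma \ref{lem_remove} gives $R(g)=0$ in $\cD'(\bR^n)$.
\end{proof}

\section{Flexibility}\label{sec_flex}

Cutting off a negative mass produces positive curvature. By distributing many small copies of the preceding metric we can raise the scalar curvature of any manifold at will.

\begin{theorem}\label{thm_flex}
Let $M$ be a closed manifold of dimension $n\ge3$, and let $\omega$ be a slow modulus which is not Dini. Given a continuous metric $\gamma$ on $M$ and numbers $\Lambda,\eta>0$, there is $g\in\cM(M)$ of class $C^\omega$, smooth outside a compact set of capacity zero, such that
\[
|g-\gamma|_\gamma<\eta,\qquad R(g)\ge\Lambda\text{ in }\cD'(M).
\]
\end{theorem}
\begin{proof}
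We may assume that $\gamma$ is smooth and $\eta<1$. Let $U$, $\nu$, $\Psi$ be as in Theorem \ref{thm_mass}, applied with $\eta/2$. A large number $\Lambda_1$ will be fixed below, depending only on $\gamma$ and $\Lambda$. After that we let a length $D$ tend to $0$.

\emph{Truncation.} Define $s$ by $\nu(S)s^{n-2}=\Lambda_1D^n$, so that $s/D\to0$. The function
\[
\xi(x)=\frac{1-U(x/s)}{\Lambda_1D^2}=\frac1{\nu(S)}\int\Bigl|\frac xD-\frac sDy\Bigr|^{2-n}\ud\nu(y)
\]
is harmonic outside $sS$, and $\xi(Dz)\to|z|^{2-n}$ in $C^1_\loc(\bR^n\setminus\{0\})$. For small $D$ we have $\xi\le1$ outside $B_{2D}$.

Fix a smooth convex function $G$ with $G=0$ on $(-\infty,1]$, $G''>0$ on $(1,3)$ and $G(\xi)=\xi-2$ for $\xi\ge3$. Put
\[
w=\frac{1-\Lambda_1D^2(G(\xi)+2)}{1-2\Lambda_1D^2}.
\]
Then $w\le1$, and $w=1$ outside $B_{2D}$. On $\{\xi\ge3\}$, which is a neighbourhood of $sS$, $w$ is a constant multiple of $U(\cdot/s)$. Moreover, $w/U(\cdot/s)\to1$ uniformly outside $sS$, and there
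\[
-\Delta w=\frac{\Lambda_1D^2G''(\xi)|\pd\xi|^2}{1-2\Lambda_1D^2}\ge0.
\]
For small $D$ the right hand side is at least $c\Lambda_1$ on the annulus
\[
O=\{x:\ 7/4<|x/D|^{2-n}<9/4\}\subset B_D.
\]

Let $g_D$ be the pushforward of $w^{4/(n-2)}e$ under $x\mapsto s\Psi(x/s)$, extended continuously to $s\Sigma$. This map is the identity outside $B_{Cs}$. The metric $g_D$ is a rescaled copy of the metric of Theorem \ref{thm_mass} times a smooth positive function. It equals $e$ outside $B_{2D}$, and $|g_D-e|\le\eta/2+o(1)$. By \eqref{conformal}, $R(g_D)\ge0$ outside $s\Sigma$ and $R(g_D)\ge c\Lambda_1$ on $O$.

\emph{Insertion.} Choose a maximal set of points $p_i\in M$ with mutual $\gamma$-distances at least $10D$. In normal coordinates at $p_i$, replace $\gamma$ by
\[
\gamma+\psi(x/D)(e-\gamma),
\]
where $\psi\in C_c^\infty(B_4)$ has values in $[0,1]$ and equals $1$ on $B_3$. Since $\gamma-e=O(|x|^2)$, $\pd\gamma=O(|x|)$ and $\pd^2\gamma=O(1)$, the curvature of the new metric is bounded by a constant $C_\gamma$ which is independent of $D$. Next, replace $e$ by $g_D$ on each of the balls $B_{3D}$.

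The result is a metric $\tilde g\in\cM(M)$ of class $C^\omega$ with $|\tilde g-\gamma|_\gamma\le\eta/2+o(1)$. It is smooth outside a compact set $\tilde\Sigma$ of capacity zero. We have $R(\tilde g)\ge-C_\gamma$ outside $\tilde\Sigma$, and $R(\tilde g)\ge c\Lambda_1$ on the copies $O_i$ of $O$.

\emph{Redistribution.} In this step, volumes and integrals refer to $\tilde g$. Partition $M$ into measurable sets $M_i$ with $B_{5D}(p_i)\subseteq M_i\subseteq B_{10D}(p_i)$. Since $\vol(M_i)\le C\vol(O_i)$, there are $\varphi_i\in C_c^\infty(O_i)$ with $0\le\varphi_i\le C$ and $\int\varphi_i=\vol(M_i)$. Set
\[
\Lambda_2=2C_\gamma+2\Lambda,\qquad f=\Lambda_2\Bigl(1-\sum_i\varphi_i\Bigr).
\]
The function $f$ is smooth and has integral zero over each $M_i$. It satisfies $|f|\le C\Lambda_2$, and it equals $\Lambda_2$ outside the $O_i$. We fix $\Lambda_1$ such that $c\Lambda_1/2-C\Lambda_2\ge2\Lambda$.

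Let $v\in W^{1,2}(M)$ be the weak solution of $-c_n\Delta_{\tilde g}v=f$ with mean zero, and let $\bar v_i$ be its mean over $B_{10D}(p_i)$. These balls have bounded overlap, and $\tilde g$ is uniformly equivalent to $\gamma$. Hence Poincar\'e's inequality gives
\[
c_n\int|\ud v|_{\tilde g}^2=\sum_i\int_{M_i}f\,(v-\bar v_i)\le C'D\,\|\ud v\|_{L^2}
\]
with $C'$ independent of $D$. Thus $v\to0$ in $W^{1,2}$. By the De Giorgi--Nash estimate \cite[Theorem 8.24]{GiTr}, $v$ is bounded in a fixed H\"older space, so $v\to0$ uniformly. Outside $\tilde\Sigma$ it is smooth.

Put $g=(1+v)^{4/(n-2)}\tilde g$. For small $D$ this metric belongs to $\cM(M)$, is of class $C^\omega$ and satisfies $|g-\gamma|_\gamma<\eta$. Outside $\tilde\Sigma$,
\[
R(g)=(1+v)^{-(n+2)/(n-2)}\bigl((1+v)R(\tilde g)+f\bigr).
\]
The last factor is at least $c\Lambda_1/2-C\Lambda_2\ge2\Lambda$ on the $O_i$, and at least $-2C_\gamma+\Lambda_2=2\Lambda$ elsewhere. Hence $R(g)\ge\Lambda$ outside $\tilde\Sigma$ for small $D$, and Lemma \ref{lem_remove} completes the proof.
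\end{proof}

\begin{corollary}\label{cor_sharp}
Let $M$ be a closed manifold of dimension $n\ge3$ and $\omega$ a slow modulus. The following are equivalent:
\begin{enumerate}
\item for all $g\in\cM(M)$ of class $C^\omega$ and all continuous $\sigma$ with $R(g)\ge\sigma$, this bound survives regularization;
\item $\int_0^1\omega(r)\,\ud r/r<\infty$.
\end{enumerate}
\end{corollary}
\begin{proof}
Theorem \ref{thm_dini} shows that (ii) implies (i). Suppose that (i) holds and (ii) fails. By Theorem \ref{thm_flex}, every smooth metric $\gamma$ on $M$ is then a uniform limit of smooth metrics with scalar curvature at least $1/2$. Gromov's theorem \cite{Gromov,Bamler} states that such a bound passes to a smooth uniform limit. This is absurd if $\gamma$ is flat on some open set.
\end{proof}

\begin{remark}
For constant $\sigma$, the proof of $R(g_t)\ge\sigma$ in Theorem \ref{thm_dini} uses only that $P^\delta_t$ is bounded on $L^1$ along some sequence $\delta\to0$. Consider a metric $g\in\cM(\bT^n)$ with $R(g)\ge1$. No smooth metric on $\bT^n$ has positive scalar curvature, so $\|P^\delta_t\|_{L^1\to L^1}\to\infty$ as $\delta\to0$ for each $t$. Hence the dependence on $\omega$ in \eqref{lone} cannot be removed.
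\end{remark}

\section{Conclusion}

Regarding curvature as a function of the smoothing operator reduces the preservation of distributional lower bounds in $W^{1,2}$ to one estimate, the uniform $L^1$ bound for the adapted kernels. This estimate holds for Dini continuous metrics, which therefore obey torus rigidity and the positive mass inequality. For every slow modulus which is not Dini the estimate fails, and no other regularization can preserve the bound, because negative mass can be hidden in a set of capacity zero. The exponent $p>2$ in \cite{LS} thus cannot be lowered to $p=2$, even for continuous metrics. In the class $C^0\cap W^{1,2}$ the scalar curvature is well defined, but in dimension at least three its sign imposes no restriction on the topology of a closed manifold.

\end{document}
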